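\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[Cocycles over diagonal actions on noncompact quotients]{Cocycles over diagonal actions on noncompact quotients of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theoremA}{Theorem A'}
\newtheorem*{theoremB}{Theorem B'}
\newtheorem*{theoremC}{Theorem C'}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}{Theorem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\SL}{\mathrm{SL}}
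\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{abstract}
We study the action of a closed subgroup $S$ of a split Cartan subgroup on $G/\Gamma$, where $\Gamma$ is a non-uniform irreducible lattice in a higher-rank semisimple Lie group $G$. No condition is placed on cocycles in the cusps. We show that all smooth $\RR$-valued cocycles are smoothly cohomologous to constants if and only if the rank of $S$ exceeds the $\QQ$-rank of $\Gamma$. The same criterion holds for locally H\"older cocycles and for time changes. In particular, the cocycle rigidity theorem of Katok and Spatzier extends to Hilbert modular quotients, and is false on $\SL(n,\RR)/\SL(n,\ZZ)$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is cocycle rigidity for Weyl chamber flows, and for their restrictions to subgroups, on noncompact quotients $G/\Gamma$ of finite volume. Our aim is to decide for which of these actions every smooth $\RR$-valued cocycle is smoothly cohomologous to a constant one. The answer turns out to depend on the lattice.

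In \cite{KS1, KS2}, Katok and Spatzier proved cocycle rigidity for the standard higher-rank abelian actions on compact manifolds, among them the Weyl chamber flows of cocompact irreducible lattices. Their proof rests on decay of matrix coefficients. Damjanovi\'c and Katok \cite{DK} introduced a geometric method that also handles H\"older cocycles over restrictions of these flows. It was developed further by Vinhage and Wang \cite{VW} and by Vinhage \cite{V}.

For non-uniform lattices, the known theorems impose a condition at infinity. The results of Mieczkowski \cite{Mi} and Ram\'irez \cite{Ra} on unipotent actions concern cocycles whose values are smooth or Sobolev vectors of $L^2(G/\Gamma)$. The work closest to ours is that of Wang \cite{Wa}, who proved rigidity of higher-rank partially hyperbolic algebraic actions for cocycles with sufficiently many derivatives in $L^2(G/\Gamma)$. A general smooth cocycle on a noncompact quotient need not even be integrable. For such a cocycle the matrix coefficients are undefined, and the series that define stable holonomies need not converge. To our knowledge, it had not been decided for any non-uniform lattice whether the Katok--Spatzier theorem holds for all smooth cocycles.

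We settle this question for every non-uniform irreducible lattice $\Gamma$ in a connected semisimple Lie group $G$ with finite center, no compact factors, and real rank at least two. Let $A\subset G$ be a connected split Cartan subgroup. Our first result is positive.

\begin{theoremA}
If $\rank_\QQ\Gamma<\rank_\RR G$, then every smooth $\RR$-valued cocycle over the $A$-action on $G/\Gamma$ is smoothly cohomologous to a constant cocycle.
\end{theoremA}

In the remaining case, which includes $\SL(n,\RR)/\SL(n,\ZZ)$ for all $n\ge3$, rigidity fails.

\begin{theoremB}
If $\rank_\QQ\Gamma=\rank_\RR G$, then some smooth $\RR$-valued cocycle over the $A$-action on $G/\Gamma$ is not cohomologous to a constant cocycle via any continuous transfer function.
\end{theoremB}

Only the regularity of the transfer function is at fault.

\begin{theoremC}
In both cases, every smooth $\RR$-valued cocycle over the $A$-action on $G/\Gamma$ is measurably cohomologous to a constant cocycle.
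\end{theoremC}

The general statements, which cover all closed subgroups of $A$ and H\"older cocycles, are in Section \ref{results}.

\section{Background, Notation, and Statement of Results}

\subsection{Cocycles}
Throughout, $G$, $\Gamma$ and $A=\exp\fa$ are as above. We put $X=G/\Gamma$ and $q=\rank_\QQ\Gamma\ge1$, and let $\mu$ be the invariant probability measure on $X$. Let $S\subset A$ be a nontrivial closed subgroup. We identify the span of $\log S$ with $\RR^k$ so that $S=\RR^j\times\ZZ^{k-j}$, and call $k$ the \emph{rank} of $S$. In particular $\ZZ^k\subset S$. For $t\in\RR^k$ we write $tx$ for $\exp(t)x$, and $w\circ t$ for the function $x\mapsto w(tx)$. The standard basis of $\RR^k$ is $e_1,\dots,e_k$, and $B(R)$ is the closed Euclidean ball of radius $R$ about $0$. For $g\in G$, $|g|$ is the distance to the identity in a right-invariant Riemannian metric. The letter $C$ denotes constants that may change from line to line.

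A \emph{cocycle} is a continuous function $c:S\times X\to\RR$ such that
\[
c(s+t,x)=c(s,tx)+c(t,x).
\]
It is \emph{smooth} if it is a $C^\infty$ function. It is \emph{locally $\beta$-H\"older}, where $0<\beta\le1$, if each $c(t,\cdot)$ is $\beta$-H\"older on compact sets. It is \emph{cohomologous to a constant} via the \emph{transfer function} $P:X\to\RR$ if
\begin{equation}\label{coh}
c(t,x)=\lambda(t)+P(tx)-P(x)
\end{equation}
for a continuous homomorphism $\lambda:S\to\RR$. When $P$ is only measurable, we require \eqref{coh} almost everywhere for each $t$.

\begin{lemma}\label{unique}
Two measurable transfer functions for the same cocycle over $\ZZ^k$ differ by a constant almost everywhere.
\end{lemma}
\begin{proof}
If $w$ is their difference, then $w\circ e_1-w$ is constant. The constant is zero because $w\circ e_1$ and $w$ have the same distribution. The map $e_1$ is ergodic, by Theorem \ref{mixing} below.
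\end{proof}

\subsection{Some standard tools}

\subsubsection{Decay of correlations}
Let $L^2_0(X)$ be the space of functions of mean zero. The following is contained in \cite[Theorem 1.12 and Section 3]{KM}; Lemma 3.1 there allows for a finite center.

\begin{theorem}[Kleinbock--Margulis]\label{mixing}
There are $l,\kappa_0,C>0$ such that
\[
|\langle u\circ g,u'\rangle|\le C\|\Ad g\|^{-\kappa_0}\|u\|_{W^l}\|u'\|_{W^l}
\]
for all $g\in G$ and all smooth vectors $u,u'\in L^2_0(X)$. Here $W^l$ is the $L^2$-Sobolev space of order $l$.
\end{theorem}

We use two consequences. For $u\in L^2(X)$ put $\omega_u(\delta)=\sup_{|g|\le\delta}\|u\circ g-u\|_2$. Convolution with a bump function at scale $\delta$ changes $u$ by at most $\omega_u(\delta)$, and produces a vector of $W^l$-norm at most $C\delta^{-l}\|u\|_2$. Hence there is $\kappa>0$ such that, with $\delta=e^{-\kappa|t|}$,
\begin{equation}\label{cov}
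|\mathrm{Cov}(u\circ t,u')|\le \omega_u(\delta)\|u'\|_2+\omega_{u'}(\delta)\|u\|_2+C\delta\|u\|_2\|u'\|_2 .
\end{equation}
Secondly, some tensor power of $L^2_0(X)$ has square-integrable matrix coefficients on a dense subspace, so it is weakly contained in the regular representation of $G$. It follows that \emph{a discrete non-amenable subgroup of $G$ has no almost invariant vectors in $L^2_0(X)$}.

\subsubsection{Reduction theory}\label{reduction}
By Margulis' arithmeticity theorem \cite{Ma}, $\Ad G=\bG(\RR)^0$ for an adjoint $\QQ$-simple group $\bG$ of $\QQ$-rank $q$, and $\Ad\Gamma$ is an arithmetic subgroup of $\bG(\QQ)$. Since $X$ is a finite cover of $\Ad G/\Ad\Gamma$, we omit $\Ad$ from the notation when using this structure.

Let $\ft$ be the real Lie algebra of a maximal $\QQ$-split torus. Let $M\exp(\ft)U$ be the Langlands decomposition of the real points of a minimal $\QQ$-parabolic subgroup containing the torus, and let $\alpha_1,\dots,\alpha_q$ be the simple $\QQ$-roots. We need the following facts from \cite{Bo}.

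\begin{theorem}[Borel]\label{siegel}
The space $M/(M\cap\Gamma)$ is compact. There are compact sets $K_0\subset\bG(\RR)$ and $\Omega\subset MU$, a finite set $\Xi\subset\bG(\QQ)$, and $\tau>0$, such that every $g\in\bG(\RR)$ can be written
\begin{equation}\label{decomp}
g=g_0\exp(a)\,\omega\,\xi\,\gamma,
\end{equation}
with $g_0\in K_0$, $\omega\in\Omega$, $\xi\in\Xi$, $\gamma\in\Gamma$, $a\in\ft$, and $\alpha_j(a)\le\tau$ for all $j$.
\end{theorem}

Let $\fu_i$ be the nilradical of the standard maximal $\QQ$-parabolic subalgebra attached to $\alpha_i$. Let $v_i$ be a rational vector spanning the top exterior power of $\fu_i$, and let $W_i$ be the $\bG$-submodule of the exterior algebra of $\g$ that it generates. The weight $\chi_i$ of $v_i$ is a nonnegative combination of simple roots in which $\alpha_i$ occurs. It is fixed by the reflections in the other simple roots, so it is a positive multiple of the $i$-th fundamental weight. Therefore
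\begin{equation}\label{cartan}
\alpha_i=\sum_j c_{ij}\chi_j,\qquad c_{ii}>0,\qquad c_{ij}\le0\ \text{ for } j\ne i .
\end{equation}
The module $W_i$ is generated from $v_i$ by the nilradical opposite to $\fu_i$. So its $\chi_i$-weight space is $\RR v_i$, and every other weight has the form
\begin{equation}\label{weights}
\chi_i-\alpha_i-\textstyle\sum_j n_j\alpha_j,\qquad n_j\ge0 .
\end{equation}

Choose a $\Gamma$-invariant lattice $\Lambda_i\subset W_i(\QQ)$, and a Euclidean norm on $W_i$ for which the weight spaces of $A$ are orthogonal. Let $a_0\in\ft$ satisfy $\alpha_j(a_0)=1$ for all $j$, and put $m_i=\chi_i(a_0)>0$. We define the \emph{height}
\[
h(g\Gamma)=\max_{1\le i\le q}\ \max_{0\ne v\in\Lambda_i}\ \frac{-\log\|gv\|}{m_i},
\qquad X_T=\{x\in X: h(x)\le T\}.
\]
We fix $b\ge1$ such that, for all $g\in G$, $t\in\RR^k$ and $x\in X$,
\begin{gather*}
|h(gx)-h(x)|\le b|g|,\qquad |h(tx)-h(x)|\le b|t|,\\
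|\exp(t)g\exp(-t)|\le e^{b|t|}|g|,
\end{gather*}
and we put $b_0=b\sqrt k$.

Each of the finitely many lattices $\xi\Lambda_i$ contains a nonzero multiple of $v_i$, and $MU$ preserves $\RR v_i$. Hence, in the notation of \eqref{decomp},
\begin{equation}\label{lower}
h(g\Gamma)\le T\quad\Longrightarrow\quad\chi_j(a)\ge-m_jT-C\quad\text{for all }j,
\end{equation}
with $C$ independent of $T$. Together with $\alpha_j(a)\le\tau$, this confines $a$ to a bounded set. Thus every $X_T$ is compact.

\subsection{Main results}\label{results}
Recall that $S\subset A$ is a closed subgroup of rank $k\ge1$ and that $q=\rank_\QQ\Gamma$.

\begin{result}\label{rigid}
Suppose $k>q$. Then every smooth cocycle over the $S$-action on $X$ is cohomologous to a constant via a smooth transfer function. Every locally $\beta$-H\"older cocycle is cohomologous to a constant via a transfer function that is locally $\beta'$-H\"older for all $\beta'<\beta$.
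\end{result}

\begin{result}\label{flexible}
Suppose $k\le q$. Then there is an infinite-dimensional space of smooth cocycles over the $S$-action on $X$, no nonzero element of which is cohomologous to a constant via a continuous transfer function. Each of these cocycles is a $C^\infty$ limit of smooth coboundaries, and satisfies $c(t,x)\to0$ as $x\to\infty$ for every $t$.
\end{result}

\begin{result}\label{measurable}
Suppose $k\ge2$. Then every locally H\"older cocycle over the $S$-action on $X$ is cohomologous to a constant via a measurable transfer function.
\end{result}

When $S=\RR^k$, a \emph{time change} is a smooth locally free $\RR^k$-action $\sigma$ on $X$ with the same orbit foliation. It is \emph{trivial} if there are $E\in\mathrm{GL}(k,\RR)$ and a smooth map $p:X\to\RR^k$ such that $\Psi(x)=p(x)x$ is a diffeomorphism and $\Psi(\sigma(s)x)=(Es)\Psi(x)$.

\begin{corollary}\label{timechange}
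Let $S$ be connected. Then all time changes of the $S$-action on $X$ are trivial if and only if $\dim S>\rank_\QQ\Gamma$.
\end{corollary}

We prove Theorem \ref{measurable} first, since Theorem \ref{rigid} builds on it.

\section{Proof of Theorem \ref{measurable}}\label{sec3}

\subsection{Strategy}
In this section $k\ge2$. We have bounds for the cocycle only on compact sets, but $c(t,x)$ can be computed along any path from $0$ to $t$ in $\ZZ^k$. So we regard the set of $z\in\ZZ^k$ with $zx\notin X_T$ as a percolation configuration, with $x$ as the random parameter. We show that its clusters are small, so that paths can go around them. This lets us replace $c$ by a measurably cohomologous cocycle with rapidly decaying correlations, to which the higher-rank argument of \cite{KS1} applies.

\subsection{Thin clusters are small}
Given $T$ and $x$, call a site $z\in\ZZ^k$ \emph{thick} if $zx\in X_T$, and \emph{thin} otherwise. Let $\cF_T(x)\subset\RR^k$ be the union of the closed unit cubes centered at the thin sites. Let $\cO_T(x)$ be its complement, and let $\cC_T(x)$ be the union of the unbounded components of $\cO_T(x)$. Note that
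\begin{equation}\label{inO}
h(tx)\le T-b_0\quad\Longrightarrow\quad t\in\cO_T(x).
\end{equation}
The next proof is a renormalization with sprinkling, of the kind used for dependent percolation in \cite{Sz}.

\begin{lemma}\label{small}
There are $T_1$ and a measurable function $\rho:X\to[1000k,\infty]$ with the following properties.
\begin{enumerate}
\item If $T\ge T_1$ and $R\ge\rho(x)$, then every component of $\cF_T(x)$ that meets $B(10kR)$ has diameter at most $R/(100k)$.
\item For every $N$ we have $\mu(\rho>R)\le C_NR^{-N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R\ge1$ put
\[
\phi_R(x)=\sup_\zeta\ \min_{t\in\zeta}h(tx),\qquad p(R,T)=\mu(\phi_R>T),
\]
where $\zeta$ ranges over the curves in $B(2R)$ joining $B(R)$ to $\partial B(2R)$. Then $|\phi_R(gx)-\phi_R(x)|\le be^{2bR}|g|$. Fix $L\ge5$ with $\kappa(L-2)\ge2b+1$, and an $R$-dense subset of $B(2LR)$ with at most $(5L)^k$ points.

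Let $0<\epsilon\le1$, and suppose $\phi_{LR}(x)>T+\epsilon$. A curve witnessing this meets both $\partial B(LR)$ and $\partial B(2LR)$. So it passes within $R$ of two points $t_1,t_2$ of the $R$-dense set with $|t_1-t_2|\ge(L-2)R$. Its diameter exceeds $4R$, so $\phi_R(t_ix)>T+\epsilon$ for $i=1,2$. Apply \eqref{cov} with
\[
u=u'=\min\bigl(1,\max(0,(\phi_R-T)/\epsilon)\bigr),
\]
and sum over the pairs $t_1,t_2$. This gives
\[
p(LR,T+\epsilon)\le C_1\bigl(p(R,T)^2+\epsilon^{-1}e^{-R}\bigr),
\]
where $C_1\ge1$ is independent of $R$, $T$ and $\epsilon$.

Put $R_n=L^nR_0$, with $R_0$ so large that $2^ne^{-R_n}\le e^{-2^{n+1}}/(4C_1^2)$ for all $n\ge0$. Choose $\tau_0$ with $p(R_0,\tau_0)\le e^{-1}/(2C_1)$, and put $\tau_{n+1}=\tau_n+2^{-n}$. Induction gives $p(R_n,\tau_n)\le e^{-2^n}/(2C_1)$. In particular $p(R_n,\tau_0+2)\le e^{-2^n}$.

Let $T_1=\tau_0+2+b_0$. Let $\rho(x)$ be the least integer $\ge1000k$ for which (1) holds with $T=T_1$, or $\infty$ if there is none. Since $\cF_T(x)$ decreases with $T$, (1) then holds for all $T\ge T_1$.

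Suppose the diameter bound fails for some $R\in[m,m+1]$, where $m$ is a large integer. Then some site $z$ with $|z|\le Cm$ is joined inside $\cF_{T_1}(x)$ to a point at distance more than $m/(200k)$. Let $n$ be maximal with $2R_n\le m/(200k)$. By \eqref{inO}, $\phi_{R_n}(zx)>\tau_0+2$. So the set of such $x$ has measure at most $Cm^ke^{-2^n}$, and $2^n\ge C^{-1}m^{\log2/\log L}$. Summing over $m$ proves (2).
\end{proof}

\subsection{Paths in the thick part}
A \emph{thick path} is a self-avoiding nearest-neighbor path of thick sites. The polygonal line through it lies in $\cO_T(x)$. Conversely, if two sites are joined by a curve in $\cO_T(x)$, then they are joined by a thick path lying within $\sqrt k$ of the curve. Indeed, the sites whose cubes contain a given point of the curve are thick and form a nearest-neighbor connected set, and the sets attached to nearby points are subsets of this one. A thick path in $B(10kR)$ has at most $CR^k$ steps.

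\begin{lemma}\label{paths}
Let $T\ge T_1$ and $R\ge\rho(x)$.
\begin{enumerate}
\item Let $D\subset B(10kR)$ be a closed cube, of any orientation, with side at least $R$. Any two connected subsets of $D\cap\cO_T(x)$ of diameter at least $R/100$ lie in the same path component of $D\cap\cO_T(x)$.
\item Every ball of radius $R/4$ inside $B(10kR)$ contains a thick path of diameter at least $R/50$.
\item A site in $B(R)$ belongs to $\cC_T(x)$ if and only if it lies in a connected subset of $\cO_T(x)\cap B(2R)$ of diameter at least $R/50$. Such sites exist.
\item Any two sites of $\cC_T(x)\cap B(R)$ are joined by a thick path in $B(10kR)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Call the two sets $Z$ and $Z'$. The components of $\cF_T(x)$ meet $D$ in finitely many disjoint compact sets $F_1,\dots,F_n$. Each $F_i$ lies in a cube $D_i$ parallel to $D$, of side $R/(100k)$ and so of diameter less than $R/100$. As $k\ge2$, the set $D\setminus D_i$ is connected, and it meets both $Z$ and $Z'$. Thus no single $F_i$ separates $Z$ from $Z'$ in $D$. If $V,V'$ are relatively open sets covering $D$, then $H_0(V\cap V')\to H_0(V)\oplus H_0(V')$ is injective by Mayer--Vietoris, since $H_1(D)=0$. Take $V=D\setminus(F_1\cup\dots\cup F_{i-1})$ and $V'=D\setminus F_i$. By induction, the union of the $F_i$ does not separate $Z$ from $Z'$.

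(2) The ball contains a two-dimensional square of sites of side $\lceil R/50\rceil$. By planar duality, either a thick path joins its top and bottom, or a chain of thin sites whose consecutive cubes touch joins its left and right sides. Lemma \ref{small} excludes the second possibility.

(3) The condition is clearly necessary, and (2) provides sites that satisfy it. Conversely, let $Z_0$ be a connected set as in the statement. For $j\ge1$, part (2) gives a connected set $Z_j\subset\cO_T(x)\cap B(2^jR)$ of diameter at least $2^jR/50$. Apply (1) at scale $R'=2^{j+1}R$ with $D=[-R',R']^k$. It shows that $Z_j$ and $Z_{j+1}$ lie in one component of $\cO_T(x)$, for every $j\ge0$. That component is unbounded.

(4) Combine (3) with (1), taking $D=[-2R,2R]^k$.
\end{proof}

\subsection{Removing the growth of the cocycle}\label{tame}
Let $c$ be a locally $\beta$-H\"older cocycle. Call $T$ \emph{admissible} if $T\ge T_1$ and the distribution function of $h$ is differentiable at $T$. Almost every $T\ge T_1$ is admissible. Fix such a $T$, so that $\mu(|h-T|\le r)\le Cr$ for all $r>0$.

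For $x$ with $\rho(x)<\infty$, let $\pi(x)$ be the site of $\cC_T(x)$ nearest to $0$, with ties broken lexicographically. By Lemma \ref{paths}, $|\pi(x)|\le\rho(x)$. Put $Q(x)=c(\pi(x),x)$. For $t\in\ZZ^k$ define
\begin{equation}\label{deff}
\begin{split}
f_t(x)&=c(t,x)+Q(tx)-Q(x)\\
&=c(t+\pi(tx),x)-c(\pi(x),x).
\end{split}
\end{equation}
These functions satisfy the cocycle identity almost everywhere.

\begin{lemma}\label{modulus}
For all $t\in\ZZ^k$, $p<\infty$ and $N$, we have $f_t\in L^p(X)$ and
\[
\|f_t\circ g-f_t\|_p\le C\bigl(\log(1/|g|)\bigr)^{-N}\qquad(0<|g|\le1/2).
\]
\end{lemma}
\begin{proof}
Put $\rho_t(x)=\rho(x)+\rho(tx)+|t|$, and let $R\ge\rho_t(x)$. Since $\cC_T(tx)=\cC_T(x)-t$, both $\pi(x)$ and $t+\pi(tx)$ lie in $\cC_T(x)\cap B(R)$. Join them by a thick path in $B(10kR)$. Then
\begin{equation}\label{sum}
f_t(x)=\sum\pm c(e_j,zx),
\end{equation}
a sum of at most $CR^k$ terms, in each of which $z$ is a site of the path. Since $X_T$ is compact, $|f_t|\le C\rho_t^k$. Hence $f_t\in L^p(X)$.

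Let $\delta=|g|$ be small and take $R=\log(1/\delta)/(20kb)$. For $z\in B(10kR)$ we have $zgx=g_z(zx)$ with $|g_z|\le\delta^{1/2}$. Let $E$ be the set of $x$ for which $\rho_t(x)>R$, or $\rho_t(gx)>R$, or $|h(zx)-T|\le b\delta^{1/2}$ for some site $z\in B(10kR)$. For every $N$,
\[
\mu(E)\le C_NR^{-N}+CR^k\delta^{1/2}.
\]
If $x\notin E$, then $x$ and $gx$ have the same thick sites in $B(10kR)$. By Lemma \ref{paths}(3), $\cC_T(x)$ and $\cC_T(gx)$ have the same sites in $B(R)$. So $\pi(gx)=\pi(x)$ and $\pi(tgx)=\pi(tx)$. We may therefore use the same path in \eqref{sum} for both points, which gives $|f_t(gx)-f_t(x)|\le CR^k\delta^{\beta/2}$. The contribution of $E$ to the $L^p$-norm is at most $2\|f_t\|_{2p}\,\mu(E)^{1/(2p)}$.
\end{proof}

\subsection{Solving the cohomology equation; proof of Theorem \ref{measurable}}

\begin{lemma}\label{solve}
Let $\lambda(t)=\int f_t\,d\mu$. There is $P_T\in L^2_0(X)$ such that $f_t=\lambda(t)+P_T\circ t-P_T$ for all $t\in\ZZ^k$.
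\end{lemma}
\begin{proof}
The function $\lambda$ is a homomorphism, so we may subtract it and assume $\lambda=0$. Put $f=f_{e_1}$ and $f'=f_{e_2}$. By \eqref{cov} and Lemma \ref{modulus}, the correlations of these functions decay faster than any power of $|t|$. Consider
\[
J(m)=\sum_{n\in\ZZ}\langle f\circ(ne_1+me_2),f\rangle .
\]
Since $f\circ e_2-f=f'\circ e_1-f'$, the series for $J(m+1)-J(m)$ telescopes to $0$. Also $J(m)\to0$ as $m\to\infty$. Hence $J(0)=0$. Writing $r_j=\langle f\circ je_1,f\rangle$, we obtain
\[
\|f_{ne_1}\|_2^2=\sum_{j\in\ZZ}\max(n-|j|,0)\,r_j=-\sum_{j\in\ZZ}\min(n,|j|)\,r_j\le\sum_{j\in\ZZ}|j||r_j|<\infty .
\]
Let $P_T$ be a weak limit point of $-\frac1n\sum_{i=1}^nf_{ie_1}$. Then $P_T\circ e_1-P_T=f$. For any $t\in\ZZ^k$, the cocycle identity shows that $f_t-P_T\circ t+P_T$ is $e_1$-invariant. It has mean zero, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measurable}]
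By \eqref{deff} and Lemma \ref{solve}, the function $P=P_T-Q$ satisfies \eqref{coh} for $t\in\ZZ^k$. For $s\in S$ we have
\[
c(s,e_1x)-c(s,x)=c(e_1,sx)-c(e_1,x).
\]
So $c(s,\cdot)-P\circ s+P$ is $e_1$-invariant, and equals a constant $\lambda(s)$ almost everywhere. The function $\lambda$ is additive. It is continuous because translation is continuous in measure.
\end{proof}

\section{Proof of Theorem \ref{rigid}}

\subsection{Strategy}
Now $k>q$, so $k\ge2$, and Theorem \ref{measurable} provides a measurable transfer function $P$. We first show that from \emph{every} point of $X_T$ one can travel arbitrarily far along the orbit without leaving $X_T$, and within any prescribed half-space. This is the only use of the hypothesis $k>q$. It gives local integrability of $P$, and it controls differences of $P$ in the directions contracted by the action. For directions that commute with the action we use uniqueness of transfer functions. Centralizers are used to similar effect in \cite{Ra} and \cite{Wa}.

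\subsection{Escaping inside a half-space}
The following lemma expresses the corner structure of the boundary of $X_T$; compare \cite{Le}.

\begin{lemma}\label{corner}
There is $T_0$ with the following property. If $T\ge T_0$ and $g\Gamma\in X_T$, then for each $i$ there is, up to sign, at most one $v\in\Lambda_i$ with $\|gv\|=e^{-m_iT}$.
\end{lemma}
\begin{proof}
Fix a decomposition \eqref{decomp} of $g$. Any such $v$ is primitive, since $h(g\Gamma)\le T$. So it suffices to show that $v'=\xi\gamma v$ lies in $\RR v_i$ when $T$ is large. Suppose it does not. All constants below are independent of $g$, $v$ and $T$.

Let $\nu$ be minimal, in the dominance order, among the $\ft$-weights for which the component $v'_\nu$ is nonzero. Then $\nu$ has the form \eqref{weights}. Write $\omega=mu$ with $m\in M$ and $u\in U$. By minimality, the $\nu$-component of $\omega v'$ is $mv'_\nu$. The projections to weight spaces are rational, so $v'_\nu$ lies in a fixed lattice, and $m$ lies in a fixed compact set. Hence
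\[
-m_iT=\log\|gv\|\ge\nu(a)-C\ge\chi_i(a)-\alpha_i(a)-C.
\]
Put $y=a+Ta_0$. The last inequality says that
\begin{equation}\label{upper}
\chi_i(y)\le\alpha_i(a)+C=\alpha_i(y)-T+C .
\end{equation}
Since $\alpha_i(a)\le\tau$, we get $\chi_i(y)\le C$. By \eqref{lower}, $\chi_j(y)\ge-C$ for all $j$. Now \eqref{cartan} gives $\alpha_i(y)\le C$, and then \eqref{upper} gives $T\le C$.
\end{proof}

Weiss \cite{We} proved that no orbit diverges when $k>q$. We need the following stronger statement.

\begin{lemma}\label{escape}
Let $T\ge T_0$, $x\in X_T$ and $R>0$, and let $\ell$ be a linear functional on $\RR^k$. Then the connected component $Z$ of $0$ in
\[
\{t\in B(R):\ \ell(t)\ge0,\ tx\in X_T\}
\]
meets $\partial B(R)$.
\end{lemma}
\begin{proof}
Suppose it does not. The set $Z$ is compact. Among the points of $Z$ that maximize $\ell$, choose $t_0$ with $|t_0|$ maximal. Write $x=g\Gamma$. The condition $tx\in X_T$ is the system of inequalities
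\[
\|\exp(t)gv\|^2\ge e^{-2m_iT}\qquad(1\le i\le q,\ 0\ne v\in\Lambda_i).
\]
Each left side is a convex function of $t$, being a nonnegative combination of exponentials of linear functionals. By Lemma \ref{corner}, at most $q$ distinct inequalities are equalities at $t_0$. By discreteness of the $\Lambda_i$, all the others hold on a common neighborhood of $t_0$.

Since $k>q$, some $w\ne0$ is annihilated by the differentials at $t_0$ of these at most $q$ functions. By convexity, their inequalities hold on the whole line $t_0+\RR w$. Thus $(t_0+rw)x\in X_T$ for all small $|r|$. We may assume $\ell(w)\ge0$. If $\ell(w)>0$, then $t_0+rw\in Z$ for small $r>0$, contradicting the maximality of $\ell(t_0)$. If $\ell(w)=0$, then both points $t_0\pm rw$ lie in $Z$ and maximize $\ell$, and one of them has larger norm than $t_0$.
\end{proof}

Given a compact set $K\subset X$, say that $T$ is \emph{adapted} to $K$ if it is admissible and $T-b_0\ge\max(T_0,\max_Kh)$. In that case Lemma \ref{escape} and \eqref{inO} give $0\in\cC_T(x)$ for all $x\in K$. So the function $Q$ of Section \ref{tame} vanishes almost everywhere on $K$. By Lemma \ref{unique},
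\begin{equation}\label{agree}
P-P_T\ \text{ is constant almost everywhere on } K.
\end{equation}

\subsection{Local integrability}
Call $Y\in\g$ an \emph{eigenvector with exponent} $\ell$ if $\Ad(\exp t)Y=e^{-\ell(t)}Y$ for all $t\in\RR^k$. There is a basis of $\g$ consisting of eigenvectors. For a given eigenvector $Y$ we put
\[
\Delta_rw(x)=w(\exp(rY)x)-w(x),\qquad r_t=re^{-\ell(t)},
\]
so that
\begin{equation}\label{commute}
\Delta_r^n(w\circ t)=(\Delta_{r_t}^nw)\circ t .
\end{equation}

\begin{lemma}\label{Lp}
Let $K\subset X$ be compact and $2\le p<\infty$. Then $P\in L^p(K)$. If $Y$ has nonzero exponent, then for every $N$
\[
\|\Delta_rP\|_{L^p(K)}\le C\bigl(\log(1/|r|)\bigr)^{-N}\qquad(0<|r|\le1/2).
\]
\end{lemma}
\begin{proof}
By \eqref{agree}, applied to a larger compact set, it suffices to prove both claims for $P_T$ on all of $X$. Choose $t\in\ZZ^k$ with $\ell(t)>0$. By \eqref{commute}, $\Delta_r(P_T\circ nt)\to0$ in $L^2(X)$ as $n\to\infty$. So Lemma \ref{solve} gives
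\[
\Delta_rP_T=-\sum_{n\ge0}(\Delta_{r_{nt}}f_t)\circ nt .
\]
By Lemma \ref{modulus}, this series converges in $L^p(X)$ for every $r$, and it obeys the stated bound for $|r|\le1/2$.

It remains to show that $P_T\in L^p(X)$. Take a root of $\fa$ that does not vanish on $\RR^k$. Take an $\mathfrak{sl}(2,\RR)$-triple whose nilpotent elements $Y_1,Y_2$ lie in its root space and in the opposite one. The elements $u_i=\exp(2Y_i)$ generate a discrete non-amenable subgroup of $G$, because their images generate a nonabelian free subgroup of $\mathrm{PSL}(2,\ZZ)$ and $G$ has finite center. This subgroup has no almost invariant vectors in $L^2_0(X)$. So the operator
\[
\Pi w=\tfrac13(w+w\circ u_1+w\circ u_2)
\]
has norm less than $1$ on $L^2_0(X)$. The operators $w\mapsto\Pi^nw-\int w\,d\mu$ therefore decay exponentially on $L^2$, and they have norm at most $2$ on $L^\infty$. By interpolation they decay exponentially on $L^p$. The first paragraph shows that $P_T-\Pi P_T\in L^p(X)$. Hence $P_T=\sum_{n\ge0}\Pi^n(P_T-\Pi P_T)$ lies in $L^p(X)$.
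\end{proof}

\subsection{Differences of the transfer function}
We treat the two regularity classes together. If $c$ is smooth, let $n\ge1$ be arbitrary and put $\gamma=n$. If $c$ is locally $\beta$-H\"older, let $n=1$ and put $\gamma=\beta$. In both cases $\Delta_r^nc(e_j,\cdot)=O(|r|^\gamma)$ uniformly on compact sets, for bounded $r$.

\begin{lemma}\label{differences}
Let $Y$ be an eigenvector, $K\subset X$ compact, $2\le p<\infty$, and $0<\eta<\min(\gamma,1)$. Then for small $r$
\[
\|\Delta_r^nP\|_{L^p(K)}\le C|r|^{\gamma-\eta}.
\]
\end{lemma}
\begin{proof}
\emph{Case 1: the exponent $\ell$ is nonzero.} Let $T$ be adapted to $K$ and put $R=|r|^{-\eta/k}$. Let $D\subset\{\ell\ge0\}$ be a cube of side $2R$, one face of which lies in $\ker\ell$ and is centered at $0$. Then $B(R)\cap\{\ell\ge0\}\subset D\subset B(R\sqrt{k+3})$.

Let $x\in K$ satisfy $\rho(x)\le R$. By Lemma \ref{escape} at level $T-b_0$, the origin lies in a connected subset of $D\cap\cO_T(x)$ of diameter at least $R$. By Lemma \ref{paths}(2), the ball of radius $R/4$ about the center of $D$ contains a thick path of diameter at least $R/50$. Lemma \ref{paths}(1) joins these two sets in $D\cap\cO_T(x)$. We obtain a thick path in $B(10kR)$ from $0$ to a site $z$ with $\ell(z)\ge\|\ell\|R/2$, all of whose sites $z'$ satisfy $\ell(z')\ge-\sqrt k\,\|\ell\|$.

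Using this path, write $c(z,\cdot)$ as a sum of at most $CR^k$ functions $\pm c(e_j,\cdot)\circ z'$. Apply $\Delta_r^n$ to the identity $P=P\circ z+\lambda(z)-c(z,\cdot)$, and evaluate at $x$. As there are only countably many $z$, this is legitimate for almost every $x$. By \eqref{commute},
\[
\Delta_r^nP(x)=(\Delta^n_{r_z}P)(zx)-\sum\pm\bigl(\Delta^n_{r_{z'}}c(e_j,\cdot)\bigr)(z'x).
\]
Here $z'x\in X_T$ and $|r_{z'}|\le C|r|$, so the sum is $O(R^k|r|^\gamma)=O(|r|^{\gamma-\eta})$.

In the first term we have $zx\in X_T$ and $|r_z|\le e^{-\|\ell\|R/2}$. The site $z$ depends on $x$, but takes at most $CR^k$ values. Sum over these values, and use the invariance of $\mu$ and Lemma \ref{Lp}. This bounds the $L^p$-norm of the first term on $K\cap\{\rho\le R\}$ by $C_NR^{k-N}$, for every $N$.

Finally, $P\in L^{2p}_{\mathrm{loc}}$. So the $L^p$-norm of $\Delta_r^nP$ on $K\cap\{\rho>R\}$ is at most $C\mu(\rho>R)^{1/(2p)}\le C_NR^{-N}$. Taking $N$ large finishes this case.

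\emph{Case 2: $\ell=0$.} Let $\mathcal Z$ be the Fr\'echet space of locally $\eta$-H\"older cocycles over $\ZZ^k$. Its seminorms are the $\eta$-H\"older norms, on compact sets, of the values at $e_1,\dots,e_k$. Fix $\psi\in C^\infty_c(X)$ with $\int\psi\,d\mu=1$. By Theorem \ref{measurable} and Lemmas \ref{unique} and \ref{Lp}, every $c'\in\mathcal Z$ has a unique transfer function $P_{c'}\in L^p_{\mathrm{loc}}(X)$ with $\int P_{c'}\psi\,d\mu=0$.

The map $c'\mapsto P_{c'}$ is linear. Its graph is closed, because a limit of constant functions in $L^p_{\mathrm{loc}}$ is constant, so that \eqref{coh} passes to limits. Hence the map is continuous.

Since $\exp(rY)$ commutes with the action, $c_r(t,\cdot)=\Delta_r^nc(t,\cdot)$ is a cocycle with transfer function $\Delta_r^nP$. Every seminorm of $c_r$ in $\mathcal Z$ is $O(|r|^{\gamma-\eta})$. This is clear if $c$ is smooth. In the H\"older case it follows by interpolation, as $c_r$ is locally $O(|r|^\beta)$ in $C^0$ and $O(1)$ in $C^\beta$. Therefore
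\[
\Bigl\|\Delta_r^nP-\int(\Delta_r^nP)\psi\,d\mu\Bigr\|_{L^p(K)}\le C|r|^{\gamma-\eta}.
\]
The integral equals $\int P\,\Delta_{-r}^n\psi\,d\mu$, which is $O(|r|^n)$.
\end{proof}

\subsection{Regularity of the transfer function; proof of Theorem \ref{rigid}}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $Y_1,\dots,Y_d$ be a basis of $\g$ consisting of eigenvectors.

Suppose $c$ is locally $\beta$-H\"older. Every $g$ near the identity is a product $\exp(r_1Y_1)\cdots\exp(r_dY_d)$ with $|r_i|\le C|g|$. So Lemma \ref{differences} gives $\|P\circ g-P\|_{L^p(K)}\le C|g|^{\beta-\eta}$ for every compact $K$. It follows that, locally uniformly, the mean oscillation of $P$ on a ball of radius $\delta$ is $O(\delta^{\beta-\eta-d/p})$. Take $\eta$ small and $p$ large. By Campanato's criterion, $P$ agrees almost everywhere with a function that is locally $\beta'$-H\"older for every $\beta'<\beta$.

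Suppose $c$ is smooth, and let $\psi\in C^\infty_c(X)$ and $Y=Y_i$. Lemma \ref{differences} and the Leibniz rule for differences give $\|\Delta_r^n(\psi P)\|_2\le C_n|r|^{n-1/2}$ for all $n$. Let $\nu$ be the spectral measure of $\psi P$ for the flow of $Y_i$. Then
\[
\int|e^{ir\theta}-1|^{2n}\,d\nu(\theta)\le C_n|r|^{2n-1},
\]
so $\nu\{R\le|\theta|\le2R\}\le C_nR^{1-2n}$ for large $R$. Thus $\nu$ has finite moments of all orders, that is, $Y_i^m(\psi P)\in L^2(X)$ for all $m$. The operator $\sum_iY_i^{2m}$ is elliptic of order $2m$. So $\psi P$ lies in every local Sobolev space, and $P$ agrees almost everywhere with a smooth function.

In both cases \eqref{coh} now holds everywhere, by continuity.
\end{proof}

\section{Proof of Theorem \ref{flexible}; proof of Corollary \ref{timechange}}

\subsection{Strategy}
When $k\le q$ there is a divergent orbit. We place bump functions on longer and longer tubes beside it. Each is constant along orbits except far out in the cusps. The sum of their coboundaries is then locally finite, while the sum of the functions is discontinuous.

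\subsection{A divergent orbit}
The next lemma is known. Its main step is due to Tamam \cite[Theorem 2.2]{Ta}, and we include a short proof.

\begin{lemma}\label{divergent}
If $k\le q$, there is $x_0\in X$ for which the map $\RR^k\to X$, $t\mapsto tx_0$, is proper.
\end{lemma}
\begin{proof}
The statement is unaffected by conjugating $S$, so we may assume $\ft\subset\fa$. Let $\pr:\fa\to\ft$ be the orthogonal projection for the Killing form. Its kernel lies in the Lie algebra of $M$. Write $\fa=\bigoplus\fa_i$ according to the simple factors of $G$. The group $\bG$ is a restriction of scalars of an absolutely simple group, so $\ft$ projects injectively to each $\fa_i$. Dually, $\pr(\fa_i)=\ft$.

Among the images of $\RR^k\subset\fa$ under the real Weyl group, choose one, $\fs$, on which $\pr$ has a kernel of least dimension. Suppose this kernel contains some $v\ne0$. Then $\pr(\fs)\ne\ft$, because $k\le q$. Consider the span of the coroots $\alpha^\vee$ with $\alpha(v)\ne0$. It is preserved by the reflections in these roots, and also by the reflections that fix $v$. So it is invariant under the Weyl group, and it contains some $\fa_i$. Hence there is a root $\alpha$ with $\alpha(v)\ne0$ and $\pr(\alpha^\vee)\notin\pr(\fs)$. For $y\in\fs$, the vector $\pr(y-\alpha(y)\alpha^\vee)$ vanishes only if $\alpha(y)=0$ and $\pr(y)=0$. Reflecting $\fs$ in $\alpha$ therefore makes the kernel smaller, a contradiction.

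So $\pr$ is injective on $\fs$. The map $a\mapsto\exp(a)\Gamma$ is proper on $\ft$, since every unbounded sequence in $\ft$ contracts some rational root vector along a subsequence. As $M/(M\cap\Gamma)$ is compact and $M$ centralizes $\ft$, the point $\exp(y)\Gamma$ stays within a bounded distance of $\exp(\pr y)\Gamma$. Thus $y\mapsto\exp(y)\Gamma$ is proper on $\fs$.
\end{proof}

\subsection{Proofs of Theorem \ref{flexible} and Corollary \ref{timechange}}

\begin{proof}[Proof of Theorem \ref{flexible}]
Take $x_0$ from Lemma \ref{divergent}. Its $\RR^k$-orbit $O$ is closed and has empty interior. Its stabilizer in $\RR^k$ is compact, hence trivial. Let $\fv$ be a linear complement of $\RR^k$ in $\g$, and put
\[
\Phi(t,y)=\exp(t)\exp(y)x_0\qquad(t\in\RR^k,\ y\in\fv).
\]
Along $\RR^k\times\{0\}$ this map is injective and a local diffeomorphism. So for each $j\ge1$ it embeds a neighborhood of $B(2j)\times\{0\}$.

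We choose closed balls $V_j\subset\fv$ with centers $y_j$ inductively, so that the tubes $\Phi(B(2j)\times V_j)$ have the following properties.
\begin{itemize}
\item $\Phi$ embeds a neighborhood of $B(2j)\times V_j$, and $|\exp y|\le e^{-2bj}$ for $y\in V_j$.
\item The tubes are disjoint from $O$ and from each other.
\end{itemize}
This is possible for two reasons. First, there are arbitrarily small $y$ with $\exp(y)x_0\notin O$, and a small ball about such a $y$ gives a tube that misses the closed invariant set $O$. Second, the earlier tubes are compact and miss $O$, so the new tube misses them once $V_j$ is close enough to $0$.

Take a smooth function $\vartheta:\RR^k\to[0,1]$ that equals $1$ on $B(1)$ and is supported in the interior of $B(2)$. Take smooth functions $\psi_j:\fv\to[0,1]$, supported in the interior of $V_j$, with $\psi_j(y_j)=1$. Define $w_j\in C_c^\infty(X)$ by
\[
w_j(\Phi(t,y))=\vartheta(t/j)\psi_j(y)
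\]
on the $j$-th tube, and by $w_j=0$ elsewhere. The gradient of $w_j$ along orbits is bounded by $C/j$. It is supported at points $g(tx_0)$ with $|t|\ge j$ and $|g|\le1$. By properness, these supports leave every compact set as $j\to\infty$.

For a bounded real sequence $\epsilon=(\epsilon_j)$ put
\[
c_\epsilon(t,x)=\sum_{j\ge1}\epsilon_j\bigl(w_j(tx)-w_j(x)\bigr).
\]
On a compact subset of $\RR^k\times X$ only finitely many terms are nonzero. So $c_\epsilon$ is a smooth cocycle over $\RR^k$, and it is the $C^\infty$ limit of its partial sums. Because the tubes are disjoint, the gradient of $c_\epsilon(\cdot,x)$ at $0$ is bounded on $X$ and tends to $0$ as $x\to\infty$. Hence $c_\epsilon(t,x)\to0$ for each $t$.

The bounded Borel function $w=\sum\epsilon_jw_j$ is a transfer function for $c_\epsilon$. Suppose the restriction of $c_\epsilon$ to $S$ also has a continuous transfer function $P$. By Lemma \ref{unique} we may assume $P=w$ almost everywhere. Near $x_j=\exp(y_j)x_0$ we have $w=\epsilon_jw_j$, so $P(x_j)=\epsilon_j$. Since $x_j\to x_0$, the sequence $\epsilon$ converges. To obtain the required space of cocycles, let $\epsilon$ range over a linear complement of the convergent sequences in $\ell^\infty$.
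\end{proof}

\begin{proof}[Proof of Corollary \ref{timechange}]
For a time change $\sigma$, the maps $t\mapsto tx$ and $s\mapsto\sigma(s)x$ are universal coverings of the same leaf. So the relation $\sigma(c(t,x))x=tx$ matches time changes with those smooth $\RR^k$-valued cocycles $c$ for which every $c(\cdot,x)$ is a diffeomorphism of $\RR^k$.

Let $k>q$. Applying Theorem \ref{rigid} to each coordinate, we write $c(t,x)=\lambda t+P(tx)-P(x)$ with $\lambda$ linear and $P$ smooth. If $\lambda t=0$ for some $t\ne0$, then Poincar\'e recurrence gives a point $x$ for which $c(nt,x)$ is bounded along a sequence $n\to\infty$. This is impossible, so $\lambda$ is invertible. Put $\Psi(x)=(\lambda^{-1}P(x))x$. Then
\[
\Psi(tx)=\bigl(\lambda^{-1}(c(t,x)+P(x))\bigr)x,
\]
which gives $\Psi(\sigma(s)x)=(\lambda^{-1}s)\Psi(x)$. On the orbit of $x$, the map $\Psi$ is induced by $t\mapsto t+\lambda^{-1}P(tx)=\lambda^{-1}(c(t,x)+P(x))$. This is a diffeomorphism of $\RR^k$ that commutes with translation by the stabilizer of $x$. So $\Psi$ restricts to a diffeomorphism of each orbit. On the normal space to the orbit, its differential agrees with that of a translation. Hence $\Psi$ is a diffeomorphism of $X$, and $\sigma$ is trivial.

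Let $k\le q$. Take a non-convergent sequence $\epsilon$ so small that the gradient of $c_\epsilon$ in $t$ is at most $1/2$ everywhere. Then $c(t,x)=t+c_\epsilon(t,x)e_1$ defines a time change. If it were trivial, then
\[
t+p(tx)-p(x)-Ec(t,x)
\]
would lie in the discrete stabilizer of $x$ for all $t$. It vanishes at $t=0$, so it would vanish identically. Then $c_\epsilon$ would have a smooth transfer function, which we have just shown to be impossible.
\end{proof}

\subsection{Remarks on the Weyl chamber flow}
Theorems A', B' and C' are the case $S=A$ of Theorems \ref{rigid}, \ref{flexible} and \ref{measurable}. A Hilbert modular group has $\QQ$-rank one, so there every $S$ of rank at least two is cocycle rigid. On $\SL(n,\RR)/\SL(n,\ZZ)$ no nontrivial $S$ is. The group $\SL(3,\RR)$ has non-uniform lattices of $\QQ$-rank one and of $\QQ$-rank two \cite{Mo}, so both behaviors occur for a single $G$.

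The Weyl chamber flow is often considered on $M_0\backslash X$, where $M_0$ is the compact part of the centralizer of $A$. This amounts to working with $M_0$-invariant cocycles, and the criterion for cocycle rigidity is the same. Suppose $k>q$. For $m\in M_0$ the function $P\circ m-P$ is constant, by Lemma \ref{unique}. These constants define a continuous homomorphism $M_0\to\RR$, so they vanish, and $P$ descends to the quotient. Suppose instead that $k\le q$. In the proof of Theorem \ref{flexible}, choose the tubes so that their $M_0$-saturations are disjoint and miss the closed null set $M_0O$. Replace each $w_j$ by its average over $M_0$, rescaled to take the value $1$ at $x_j$. For non-convergent $\epsilon$, the same argument gives a smooth $M_0$-invariant cocycle with no continuous transfer function.

\end{document}
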